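\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Amp}{Amp}
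\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\Large\bfseries\sffamily Autoequivalences of crepant resolutions\\[0.5ex]
with one-dimensional fibres}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
\small\noindent
We compute the group of derived autoequivalences of a smooth projective variety, of any
dimension, whose curves of canonical degree zero form the fibres of a crepant contraction to
compound Du Val singularities. The answer is expressed by fundamental groups of affine
hyperplane arrangements. We also find a weak Fano fourfold with finitely many automorphisms
whose autoequivalence group is not finitely generated.
\end{quote}

\bigskip

\noindent
A smooth projective variety with ample or anti-ample canonical bundle has only standard
autoequivalences \cite{BO}. Broomhead and Ploog \cite[Theorem~1]{BP} treated surfaces with
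$-K_X$ big whose $-2$-curves form chains of type $A$. They showed that spherical twists supply
the missing generators, and they obtained a semi-direct decomposition under a splitting
hypothesis on the Picard group. Theorem~\ref{thm:main} below extends this description to every
dimension and every Dynkin type, and needs no splitting hypothesis. The contraction of the
curves of canonical degree zero may be small, divisorial or a mixture of both, and its target
may have non-isolated singularities.

The proof in \cite{BP} rests on the type $A$ results of Ishii, Ueda and Uehara \cite{IU,IUU};
see \cite{Ue} for further surfaces of that type. For Kleinian singularities and threefold
flops, the relevant arrangements are known from work of Bridgeland, Toda, Iyama, Hirano and
Wemyss \cite{Br,Tod,IW,HiW}. There, a component of the stability manifold covers the complement
of the arrangement. This produces autoequivalences, but it does not say whether there are
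others, or what the relations are. Hara and Wemyss \cite{HaW} classify t-structures on the null
category, where the arrangement is finite. The work closest to ours is that of Shimpi
\cite{Sh}, who classifies the hearts lying one tilt away from perverse sheaves. Tomonaga
\cite{Tom} describes tilting bundles through the same arrangements. Section~\ref{sec:hearts}
establishes, in any dimension, the parts of \cite{IW,Sh,Tom} that we need.

The new step is in Section~\ref{sec:local}. We pass from t-structures to bounded preaisles,
which are closed under intersection, and show that each of them is adapted to some crepant
resolution. A contractible complex of a kind familiar from Garside theory \cite{Be,Ha} then
gives generators and relations together. The local groups are glued over the singular locus in
Section~\ref{sec:proof}; compare \cite{KS,IO} for local-to-global results of a similar flavour.

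The gluing has an effect with no counterpart on the surfaces of \cite{BP}, where finitely many
twists generate the group over the standard autoequivalences. By Theorem~\ref{thm:fourfold},
such finiteness fails for a fourfold with $-K_X$ nef and big.

\section{Setup and Results}

\noindent
Let $X$ be a smooth, connected, projective variety of dimension $n\ge2$ over $\C$, and put
$\D(X)=D^b(\Coh(X))$. We write $A(X)=(\Pic(X)\rtimes\Aut(X))\times\Z[1]$ for the group of
standard autoequivalences. A singular point of an $n$-fold is \emph{compound Du Val} (cDV) if
some regular sequence $t_1,\dots,t_{n-2}$ in its henselian local ring cuts out a Du Val
singularity. Consider the following conditions.
\begin{itemize}
\item[(1)] There is a crepant birational morphism $f\colon X\to Y$ onto a normal, Gorenstein,
projective variety which contracts exactly the curves $C$ with $K_X\cdot C=0$.
\item[(2)] The fibres of $f$ have dimension at most one, and the singularities of $Y$ are cDV.
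\item[(3)] $\Aut(X)=\Aut(Y)$, and the subgroup of $\Pic(X)$ spanned by the exceptional divisors
has an $\Aut(X)$-invariant complement $P'$.
\end{itemize}
Assume (1) and (2). Then $f$ is an isomorphism exactly over the smooth locus $Y^\circ$. For a
closed point $y\in Y$, let $R_y$ be the henselian local ring and $X_y=X\times_Y\Spec R_y$. The
curves $C_1,\dots,C_m$ over $y$ are smooth and rational, and their degrees identify $\Pic(X_y)$
with $\Z^m$ \cite[\S3.4]{V1}.

The preimage in $X_y$ of a Du Val section is a complete intersection surface with trivial
dualising sheaf. It is normal, since a conductor would give a divisor of negative discrepancy.
So it is a partial crepant resolution, and the $C_i$ are among the nodes of the Dynkin diagram.
The \emph{restricted roots} are the non-zero vectors of $\bigoplus\Z C_i$ obtained from roots by
deleting the coefficients of the other nodes. For an exceptional prime divisor $E\subset X_y$,
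let $\ell_E$ be its generic fibre. We set
\begin{align*}
P_y&:=\Pic(X_y), &Q_y&:=\langle E\mid E\text{ exceptional}\rangle\subset P_y,\\
s_E(D)&:=D-2\,\frac{D\cdot\ell_E}{E\cdot\ell_E}\,E,
 &W_y&:=\langle s_E\mid E\text{ exceptional}\rangle\subset\mathrm{GL}(P_y),
\end{align*}
\[ M_y:=\{z\in P_y\otimes\C\mid z\cdot\gamma\notin\Z\text{ for all restricted roots }\gamma\}. \]
The group $P_y\rtimes W_y$ acts on $M_y$. Using the convex set $\{\im z\text{ ample}\}$ as base
point, define
\[ G_y:=\pi_1^{\rm orb}\bigl(M_y/(P_y\rtimes W_y)\bigr)\ \supset\
   B_y:=\pi_1^{\rm orb}\bigl(M_y/(Q_y\rtimes W_y)\bigr). \]
These are the groups of all lifts of $P_y\rtimes W_y$ and $Q_y\rtimes W_y$ to the universal
cover $\widetilde M_y$. They are trivial if $y$ is smooth.

For a closed point $y'$ of a small \'etale neighbourhood of $y$, restriction of line bundles
gives $r\colon M_y\to M_{y'}$, with base-point preserving lift $\tilde r$. Given $b\in G_y$, on a
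small enough neighbourhood there is a unique $r_*b\in G_{y'}$ with
$\tilde r\circ b=(r_*b)\circ\tilde r$. These assertions, and the action of $W_y$ on $M_y$, are
proved along the way. Finally, put
\[ B(X):=\Bigl\{(b_y)\in\prod_yB_y\Bigm|
   \text{each $y$ has an \'etale neighbourhood where } b_{y'}=r_*b_y\Bigr\}. \]
No derived category enters this definition.

\begin{theorem}\label{thm:main}
If $X$ satisfies (1) and (2), there is an exact sequence
\[ 1\to B(X)\to\Aut(\D(X))\to(\Cl(Y)\rtimes\Aut(Y))\times\Z[1]\to1 . \]
If (3) holds as well, then $\Aut(\D(X))=\bigl(B(X)\rtimes(P'\rtimes\Aut(X))\bigr)\times\Z[1]$.
\end{theorem}

When $Y$ has isolated singularities, $B(X)$ is just the finite product of the $B_y$. The next
result gives classes of varieties to which the theorem applies.

\begin{theorem}\label{thm:classes}
Conditions (1) and (2) hold in each of the following cases.
\begin{itemize}
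\item[(a)] $X$ is a surface, and $K_X$ or $-K_X$ is big.
\item[(b)] $X$ is a threefold, $K_X$ or $-K_X$ is nef and big, and $K_X$ is numerically trivial
on no surface in $X$.
\item[(c)] $X$ is toric of any dimension, $-K_X$ is nef, and $K_X$ is numerically trivial on no
surface in $X$.
\end{itemize}
In case (a), $B(X)$ is the group generated by all spherical twists, and it is a product of
affine braid groups of types $ADE$. In case (c), $B(X)$ is the inverse limit of the groups $B_y$
over the finitely many torus orbits of $Y$.
\end{theorem}

For surfaces $\Aut(Y)=\Aut(X)$, so case (a) contains \cite[Theorem~1]{BP} over $\C$.

\begin{theorem}\label{thm:fourfold}
Take the double cover of $\PP^4\times\PP^1$ branched along a general divisor of bidegree $(2,2)$,
and let $X$ be a general divisor of bidegree $(e,1)$ in it. Then $X$ is a smooth fourfold, which
is weak Fano for $e=2$ and minimal of general type for $e\ge5$. In these cases $A(X)$ is finitely
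generated, but $\Aut(\D(X))$ is not.
\end{theorem}

\begin{remark}
We do not treat all varieties with $\pm K_X$ big. Fibres of dimension at least two are excluded,
and in dimension at least three the contraction $f$ has to be assumed when $\pm K_X$ is not nef.
For non-toric $X$ of dimension at least four, we keep the cDV condition as a hypothesis.
\end{remark}

\section{Algebraic hearts and their models}\label{sec:hearts}

\noindent
In this section and the next, we fix a singular point $y$ and write $R,X,P,Q,W,M$ for
$R_y,X_y$ and so on. Let $Z$ be the reduced closed fibre. For closed $K\subset Z$, let $\Coh_K$
and $\D_K$ consist of the sheaves and complexes on $X$ supported on $K$. Equivalences are
$R$-linear equivalences of dg enhancements. An object is \emph{normalised} if it lies in degree
$0$ at the generic point, and an equivalence is normalised if it preserves this property.

The cycle class and $\chi$ identify $K_0(\D_Z)$ with $\bigoplus\Z C_i\oplus\Z\delta$, where
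$\delta$ is the class of a point. For $F\in\D(X)$ and $E\in\D_Z$ we have
\begin{equation}\label{eq:RR}
\chi(F,E)=\rk(F)\chi(E)-\det(F)\cdot E .\tag{RR}
\end{equation}
We identify $P_\R$ with $\delta^\perp\subset\Hom(K_0(\D_Z),\R)$. We also identify it with the
affine hyperplane $\theta(\delta)=1$, by sending $\beta$ to $\theta_\beta(E)=\chi(E)-\beta\cdot E$.

A \emph{brick} is an object with endomorphism ring $\C$. The \emph{tilt} of a heart at a torsion
pair $(\cT,\cF)$ is $\langle\cF[1],\cT\rangle$. The \emph{simple tilt} at a simple object $S$ is
the tilt at $\cT={}^\perp S$. An object is \emph{$\theta$-semistable} if $\theta$ vanishes on it
and is $\le0$ on its subobjects. Let $\cT_\theta$ consist of the objects all of whose non-zero
quotients have $\theta>0$, and $\cF_\theta$ of those all of whose non-zero subobjects have
$\theta<0$.

\begin{lemma}\label{lem:gallery}
Let $\cW$ be the heart of a bounded t-structure, of finite length, with finitely many and at
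least two simple objects. Let $\delta$ be the class of a non-zero object, and suppose that
bricks have only finitely many classes modulo $\Z\delta$. Call $\theta$ generic if
$\theta(\delta)=1$ and $\theta$ vanishes on no brick. For torsion pairs $(\cT_i,\cF_i)$ with
$\cT_1\supset\dots\supset\cT_r$, one of the following holds.
\begin{itemize}
\item[(a)] $\cT_r=\cT_\theta$ for a generic $\theta$, and the tilt at $\cT_r$ is reached by
finitely many simple tilts.
\item[(b)] There is $0\ne\xi\in\delta^\perp$ with $\xi\ge0$ on $\cT_r$ such that, for each $i$,
either $\xi\ge0$ on $\cT_i$ or $\xi\le0$ on $\cF_i$.
\end{itemize}
\end{lemma}

\begin{proof}
An object of a torsion class is filtered by bricks in that class: pass to the image and cokernel
of a non-invertible endomorphism. The dual statement holds for torsion-free classes. For generic
$\theta$ there are no non-zero semistable objects, so $(\cT_\theta,\cF_\theta)$ is a torsion
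pair. It depends only on the chamber of $\theta$ in the locally finite arrangement defined by
the bricks. The functional $\theta$ can be taken rational and is positive on the non-zero
objects of the tilt $\cW_\theta$, so $\cW_\theta$ has finite length. Its simple objects
therefore form a basis of $K_0$, and the functionals that are $\ge0$ on $\cW_\theta$ form a
simplicial cone $\sigma$.

Start with $\theta$ positive on $\cW$. Suppose that $\cT_\theta\supsetneq\cT_r$ and that
$\cT_\theta$ is comparable with every $\cT_i$. A non-zero $\xi\in\sigma\cap\delta^\perp$ would
satisfy (b), so assume that there is none. Let $\cT_j$ be the largest member of the chain
strictly contained in $\cT_\theta$. Choose $0\neq E\in\cF_j\cap\cT_\theta$ and a simple
subobject $S$ of $E$ in $\cW_\theta$. Then $S\in\cT_\theta$, and the kernel of $S\to E$ in $\cW$
lies in $\cF_\theta\subset\cF_j$. Hence $S\in\cF_j$, and
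\[ \cT_j\subset\cT':=\cT_\theta\cap{}^\perp S\subsetneq\cT_\theta . \]
Take $\theta_1$ with $\theta_1(\delta)=1$ in the interior of the facet $\sigma\cap S^\perp$. It
is positive on non-zero objects of $\cT'$ and negative on those of $\cF_\theta$. By local
finiteness and filtration by bricks, the same holds for a nearby generic $\theta'$ with
$\theta'(S)<0$. Proper subobjects of $S$ in $\cW$ lie in $\cF_\theta$, because their
$\cT_\theta$-parts are also proper subobjects in $\cW_\theta$. So $S\in\cF_{\theta'}$ and
$\cT_{\theta'}=\cT'$. In particular, $\cW_{\theta'}$ is the simple tilt of $\cW_\theta$ at $S$.

We repeat this step. If it never ends, we get functionals $\theta^{(k)}$ in distinct chambers,
so they tend to infinity. Pass to a subsequence whose directions converge to some
$0\ne\xi\in\delta^\perp$ and on which, for each $i$, the direction of inclusion between $\cT_i$
and $\cT_{\theta^{(k)}}$ is constant. This $\xi$ satisfies (b).
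\end{proof}

A normalised tilting object $T\in\D(X)$ defines a bounded heart
\[ \cH=\{E\in\D_Z\mid\Hom(T,E[i])=0\text{ for }i\ne0\}, \]
the category of finite length modules over $\Lambda=\End(T)$. We call such hearts
\emph{algebraic}, and take $T=\bigoplus T_i$ basic. The $\chi(T_i,-)$ are dual to the $m+1$
simple objects, and $\delta$ has the positive coordinates $\rk T_i$. Grothendieck duality makes
$\RHom(F,F)$ self-dual over $R$ for every $F\in\D(X)$. Thus $\Lambda$ is maximal Cohen--Macaulay.

Van den Bergh \cite{V1} constructs a globally generated tilting bundle
$\cO\oplus\bigoplus V_i$ with $\det V_i\cdot C_j=\delta_{ij}$. Its heart, the \emph{standard}
one, is the tilt of $\Coh_Z$ at the class of globally generated sheaves. For any algebraic
$\cH$, let $\cA(\cH)$ be the set of hyperplanes $B^\perp$, where $B\in\cH$ is a brick whose
class is not in $\Z\delta$.

\begin{lemma}\label{lem:roots}
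Let $\cH$ be an algebraic heart.
\begin{itemize}
\item[(i)] Bricks have finitely many classes modulo $\Z\delta$. A functional $\theta$ lies on a
hyperplane of $\cA(\cH)$ if and only if there is a $\theta$-semistable object with class outside
$\Z\delta$.
\item[(ii)] For the standard heart, the hyperplanes are given by $\beta\cdot\gamma=k$, with
$\gamma$ a restricted root and $k\in\Z$.
\item[(iii)] A simple tilt of $\cH$ is algebraic and has the same hyperplanes.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $R_0=R/(t_1,\dots,t_{n-2})$ be the Du Val section. Its punctured spectrum lies in the
regular locus of $R$, where $T$ is a vector bundle. The reflexive algebra
$\Lambda\otimes R_0$ is thus the endomorphism ring of a basic reflexive $R_0$-module. So it
equals $e\Pi e$, where $\Pi$ is the endomorphism ring of the sum of all indecomposable reflexive
modules and $e$ is a sum of vertex idempotents. By the McKay correspondence, finite length
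$\Pi$-modules are nilpotent modules over the affine preprojective algebra.

A brick $B$ is killed by the maximal ideal of $R$. Hence $B=e\widetilde B$ for a unique
$\Pi$-module $\widetilde B$ with no non-zero submodule or quotient killed by $e$, and
$\widetilde B$ is a brick. Its dimension vector $\alpha$ satisfies
$(\alpha,\alpha)=2-\dim\Ext^1(\widetilde B,\widetilde B)$ by \cite[Lemma~1]{CB}. So either
$\alpha$ is a real root and $\widetilde B$ is rigid, or $\alpha$ is imaginary. This gives the
finiteness.

Now let $\alpha$ be a positive real root and $\theta(e\alpha)=0$. We claim that there is a
$\theta$-semistable object of class $e\alpha$. This is a closed condition on $\theta$, so we may
assume $\theta(\delta)\ne0$. Extend $\theta$ by zero to the other vertices. Reflection at a
vertex where $\theta$ is non-zero gives an equivalence between categories of semistable
$\Pi$-modules, acting on dimension vectors by the reflection \cite{SY,BKT}. Such reflections
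make $\pm\theta$ dominant. Then $\alpha$ is supported on vertices where $\theta$ vanishes, and
the semisimple module is semistable. So a semistable $N$ of dimension $\alpha$ exists, and $eN$
is semistable too. This proves the claim and the `only if' part. For the converse, take a stable
factor with class outside $\Z\delta$. We also see that $\cA(\cH)$ consists of the
$(e\alpha)^\perp$ with $e\alpha\notin\Z\delta$.

(ii) On the section, $V_i$ gives the reflexive module of the node $C_i$ \cite{AV}, and $\cO$
gives that of the extending node. By \eqref{eq:RR}, a finite root plus $k$ times the minimal
imaginary root restricts to a class with $\chi=k$ whose cycle is minus the restricted root.

(iii) The simple tilt $\cH'$ at $S$ is the heart of the silting mutation $T'$ of $T$ at the
corresponding summand \cite{AI}. The complex $\RHom(T',T')$ is self-dual and lies in degrees
$\le0$, so it lies in degree $0$. Thus $T'$ is tilting. It shares a summand with $T$, so it is
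normalised.

Suppose $\theta(S)<0$. Then the $\theta$-semistable objects of either heart lie in
$\cH\cap\cH'={}^\perp S$. Let $E\in{}^\perp S$. A subobject of $E$ in $\cH'$ maps onto a
subobject in $\cH$, with kernel filtered by $S$. A subobject in $\cH$ contains a subobject in
$\cH'$, with quotient filtered by $S$. So the two notions of semistability agree. By (i), the
two countable unions of linear hyperplanes agree on an open half-space. Both contain its
boundary $S^\perp$, so they coincide.
\end{proof}

\begin{lemma}\label{lem:sheaves}
Let $K\subset Z$ be a connected union of curves, and let $(\cT,\cF)$ be a torsion pair in
$\Coh_K$. Suppose that, for every curve $C\subset K$, the sheaf $\cO_C(k)$ lies in $\cT$ for
$k\gg0$ and not for $k\ll0$. Then, for a non-empty open set of degrees
$(\beta\cdot C)_{C\subset K}$, the functional $\theta_\beta$ is positive on $\cT\setminus0$ and
negative on $\cF\setminus0$. If $K=Z$, the tilt is algebraic, and is reached by simple tilts
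from the standard heart twisted by any sufficiently negative power of an ample bundle.
\end{lemma}

\begin{proof}
Let $L$ be very ample and let $F$ be the scheme-theoretic closed fibre. If $G\in\cT$ and
$H^1(G\otimes L^N)\neq0$, then Nakayama's lemma and duality on $F$ give a non-zero map
$G\to\Gamma_K(\omega_F)\otimes L^{-N}$. The pure sheaf $\Gamma_K(\omega_F)$ is filtered by line
bundles on curves, and $\cO_C(k)\in\cF$ for $k\ll0$. So there is no such map once $N$ exceeds a
bound independent of $G$. By Castelnuovo--Mumford regularity, $\cT\otimes L^N$ consists of
globally generated sheaves for $N\gg0$.

Let $\cW$ be the intersection of $\D_K$ with the standard heart twisted by $L^{-N}$. It is a
finite length heart of $\D_K$, and $\langle\cF[1],\cT\rangle$ is its tilt at a torsion class
containing $\cO_C(k)$ and $\cO_C(-k)[1]$ for $k\gg0$. No non-zero $\xi\in\delta^\perp$ is $\ge0$
on these objects. So alternative (a) of Lemma~\ref{lem:gallery} holds, and we conclude by
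Lemma~\ref{lem:roots}(iii).
\end{proof}

A \emph{model} is a projective crepant resolution $X'\to\Spec R$ with fibres of dimension at most
one, together with a normalised equivalence $\D(X')\cong\D(X)$. Its \emph{points} are the images
of the skyscraper sheaves of closed points; they have class $\delta$ by \eqref{eq:RR}. We
identify models with the same points. The points determine the heart of coherent sheaves, and
hence the ample cone $\Amp(X')\subset\delta^\perp$. All statements above apply to any model.

We call $X'$ a \emph{model of} $\cH$ if its points lie in $\cH$. The \emph{alcove} of $\cH$ is
the set of $\beta$ with $\theta_\beta$ positive on $\cH\setminus0$; it is a chamber of
$\cA(\cH)$. For $\omega\in\delta^\perp$, let $\cH^\omega$ be the abelian category of
$(-\omega)$-semistable objects.

\begin{lemma}\label{lem:models}\leavevmode
\begin{itemize}
\item[(i)] The algebraic hearts with a given model $X'$ have the same hyperplanes, and there is
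exactly one such heart $\cH_a(X')$ for each alcove $a$. If each point of $X'$ lies in some shift
of an algebraic heart $\cH$, then $X'$ is a model of $\cH$.
\item[(ii)] Let $\omega$ be nef on a model of $\cH$, and let $J$ be the union of the curves of
degree zero. Then $\cH^\omega=\bigoplus_K(\cH\cap\D_K)$, where $K$ runs through the connected
components of $J$ and the closed points outside $J$.
\item[(iii)] The map $X'\mapsto\Amp(X')$ is a bijection from the models of $\cH$ to the
chambers of the finite arrangement cut out by $\cA(\cH)$ on $\delta^\perp$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For very general $\beta$, Lemma~\ref{lem:sheaves} applies to the torsion pair of sheaves on
$X'$ defined by $\theta_\beta$. The tilt is algebraic, contains the points, and has the
hyperplanes of the standard heart of $X'$ by Lemma~\ref{lem:roots}.

Conversely, suppose that each point lies in a shift of $\cH$. Then each derived fibre of $T$ on
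$X'$ lies in a single degree. Being normalised, $T$ is a vector bundle, so the points lie in
$\cH$. For a sheaf $G$ on the closed fibre, $\RHom(T,G)$ lies in degrees $0$ and $1$. So $\cH$
is a tilt of the heart of sheaves, and any $\beta$ in its alcove determines the torsion pair.

(ii) If $E\in\cH^\omega$, then $\omega\ge0$ on the subobject $H^{-1}(E)[1]$. This forces both
cohomology sheaves to have degree zero. Conversely, if they do, then a subobject $E'$ has
$H^{-1}(E')\subset H^{-1}(E)$, so $\omega\cdot E'=\omega\cdot H^0(E')\ge0$.

(iii) For $\omega$ ample on $X'$, part (ii) identifies the points with the simple objects of
$\cH^\omega$. So $\omega$ determines the model, and lies on no hyperplane by
Lemma~\ref{lem:roots}(i). The facets of $\Amp(X')$ are cut out by the bricks $\cO_C(k)$ with
$k\gg0$. Thus $\Amp(X')$ is a chamber.

For existence, take a general integral $\omega$ in a chamber. Let $X'$ be the main component of
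the moduli space of $(-\omega)$-stable $\Lambda$-modules of dimension vector $\delta$. It is
projective and birational over $\Spec R$. Let $B$ be a point of the closed fibre. The rigid
$\Pi$-modules are countable in number. If $\widetilde B$ is not rigid, its dimension vector is
the minimal imaginary root. It is stable for the extension of $-\omega$ by zero, hence for a
fixed nearby generic parameter. Such nilpotent modules are parametrised by the exceptional curve
of the minimal resolution \cite{CS}. So the closed fibre of $X'$, and with it every fibre, has
dimension at most one.

Now $\Lambda$ is a non-commutative crepant resolution, and $X'\times_RX'$ has dimension at most
$d+1$ over each $d$-dimensional localisation of $R$. Under these hypotheses,
\cite[Theorem~6.3.1]{V2} says that $X'$ is a crepant resolution and that the universal module
gives a derived equivalence. So $X'$ is a model of $\cH$. For a curve $C\subset X'$ and the
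least $k$ with $\cO_C(k)\in\cH$, there is an exact sequence
$0\to\cO_C(k)\to\cO_x\to\cO_C(k-1)[1]\to0$ in $\cH$. Stability gives $\omega\cdot C>0$.
\end{proof}

\section{Preaisles and the local autoequivalence group}\label{sec:local}

\begin{theorem}\label{thm:local}
The universal cover of $M$ is contractible. The group of normalised autoequivalences of $\D(X)$
is $G_y$, and those that are trivial over the regular locus of $R$ form the subgroup $B_y$.
\end{theorem}

For unrestricted root systems, the first assertion is a theorem of Paolini and Salvetti
\cite{PS}, which we do not use.

A \emph{bounded preaisle} is a full subcategory $\cV\subset\D_Z$ closed under $[1]$, extensions
and summands, with $\D_Z^{\le-N}\subset\cV\subset\D_Z^{\le N}$ for some $N$. This notion does not
depend on the model. Put $\cH(\cV)=\cV\cap\cV[1]^\perp$. A \emph{model of} $\cV$ is a model each
of whose points has a shift in $\cH(\cV)$. For the aisle of an algebraic heart this agrees with
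the earlier definition, by Lemma~\ref{lem:models}(i). A common model of $\cV$ and $\cV'$ is a
model of $\cV\cap\cV'$: for each point, take the larger of the two shifts.

\begin{lemma}\label{lem:structure}
Suppose that $\cV$ has a model. Then there are an algebraic heart $\cH$, a decomposition
$\cH^\omega=\bigoplus_K\cW_K$ as in Lemma~\ref{lem:models}(ii), and integers $p_K$ such that:
\begin{itemize}
\item[(i)] $\cW_K[-p_K]\subset\cH(\cV)$.
\item[(ii)] Let $E\in\cV$ and $F\in\cW_K$. If a map $E\to F[-p_K]$ factors through no proper
subobject of $F$ in $\cW_K$, then its fibre lies in $\cV$.
\item[(iii)] Every model of $\cV$ is a model of $\cH$.
\end{itemize}
\end{lemma}

\begin{proof}
Call the given model $X$, and let $\cO_x[-p(x)]\in\cH(\cV)$. For a curve $C$, let $t(C)$ be the
largest degree in which an object of $\cV$ has cohomology at the generic point $\eta_C$. Since
$\Hom(\cV,\cO_x[-i])=0$ for $i>p(x)$, we have $t(C)\le p(x)$ for $x\in C$, and
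\[ \cV\subset\cU:=\{E\mid H^i(E)_x=0\text{ for }i>p(x),\
   H^i(E)_{\eta_C}=0\text{ for }i>t(C)\}. \]
Objects of $\cU$ with finite support lie in $\cV$. Every nef line bundle is $\cO(H)$ for an
effective divisor $H$ meeting $Z$ in a finite set. The triangle $E\to E(H)\to E(H)|_H$ therefore
shows that $\cV$ is stable under nef twists.

For $L$ ample, $\cV^+=\bigcup_kL^{-k}\otimes\cV$ is a bounded preaisle stable under all line
bundles. Resolving $\cO_C$ by sums of line bundles, and using $\D_Z^{\le-N}\subset\cV$, we get
$E\otimes^{\mathrm L}\cO_C\in\cV^+$ for all $E\in\cV$. This complex comes from $C\cong\PP^1$, so
it is the sum of its shifted cohomology sheaves. For suitable $E$ it has a line bundle on $C$ as
a summand in degree $t(C)$. Hence $\cO_C(k)[-t(C)]\in\cV$ for $k\gg0$.

Now use the triangles $\cO_x[-1]\to\cO_C(k-1)\to\cO_C(k)$. They show that
$\cO_C(k)[1-t(C)]\in\cV$ for all $k$. If $p(x)>t(C)$ for some $x\in C$, they show that even
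$\cO_C(k)[-t(C)]\in\cV$ for all $k$. Let $J$ be the union of the curves for which this last
conclusion fails. On a connected component $K$ of $J$, the functions $p$ and $t$ then take one
and the same value $p_K$. For a point $K=\{x\}$ outside $J$, put $p_K=p(x)$. Filtering
cohomology sheaves by points and line bundles on curves gives
\[ \cU[1]\subset\cU^-:=\{E\in\cU\mid H^{t(C)}(E)_{\eta_C}=0\text{ for }C\subset J\}\subset\cV . \]

For a component $K$, the class $\cT_K=\{G\in\Coh_K\mid G[-p_K]\in\cV\}$ is thus closed under
quotients and extensions. It is part of a torsion pair $(\cT_K,\cF_K)$ satisfying the hypothesis
of Lemma~\ref{lem:sheaves}. We claim that
\[ \cV=\{E\in\cU\mid\Hom(E,\cF_K[-p_K])=0\text{ for all components }K\}. \]
For $E\in\cU$ and $G\in\Coh_K$, a map $E\to G[-p_K]$ is the same as a map $H^{p_K}(E)\to G$. If
the latter is onto, the fibre lies in $\cU$, so $E\in\cV$ implies $G\in\cT_K$. This proves one
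inclusion. For $E$ in the right-hand side, let $G_K$ be the quotient of $H^{p_K}(E)$ by its
largest subsheaf vanishing at the generic points of $K$. Then $G_K\in\cT_K$, and the fibre of
$E\to\bigoplus G_K[-p_K]$ lies in $\cU^-$. This proves the claim.

By Lemma~\ref{lem:sheaves}, a single very general $\beta$ defines all the pairs
$(\cT_K,\cF_K)$. Let $\cH$ be the heart of $X$ whose alcove contains $\beta$, and let $\omega$
be nef with zero set $J$. Then $\cW_K=\langle\cF_K[1],\cT_K\rangle$ for components $K$, and
$\cW_K=\Coh_K$ for points. By the claim, $E\in\cV$ if and only if
\begin{equation}\label{eq:V}
\begin{aligned}
H^i(E)_{\eta_C}&=0&&\text{for }C\not\subset J\text{ and }i>t(C),\\
\Hom(E,\cW_K[-i])&=0&&\text{for all }K\text{ and }i>p_K.
\end{aligned}\tag{$*$}
\end{equation}
This gives (i). The hypothesis of (ii) says that $\Hom(F,G)\to\Hom(E,G[-p_K])$ is injective for
all $G\in\cW_K$. So the fibre satisfies \eqref{eq:V} by the long exact sequence.

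For (iii), let $E\in\cH(\cV)$ be a shifted point of another model, and let $\iota\colon C\to X$
be a curve not in $J$. Suppose that $E_{\eta_C}\neq0$, with lowest cohomology in degree $i$.
Then $\iota^!E$ has a line bundle summand in degree $i$, giving a non-zero map
$\cO_C(k)[-i]\to E$. If $i<t(C)$, its source lies in $\cV[1]$, which is impossible. So
$E_{\eta_C}$ lies in a single degree, contradicting $[E]=\pm\delta$.

Being indecomposable, $E$ therefore lies in one $\D_K$. Now $\cW_K[-p_K]$ is a bounded heart of
$\D_K$ contained in $\cH(\cV)$, and $\cH(\cV)$ has no negative extensions. Hence
$E\in\cW_K[-p_K]$, and Lemma~\ref{lem:models}(i) applies.
\end{proof}

Call a chain of bounded preaisles $\cV_0\supset\dots\supset\cV_r$ \emph{short} if
$\cV_r\supset\cV_0[1]$.

\begin{lemma}\label{lem:short}
The members of a short chain have a common model.
\end{lemma}

\begin{proof}
Assume first that $\cV_0$ has a model, and apply Lemma~\ref{lem:structure} to $\cV_0$. Since
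$\cV_0[1]\subset\cV_i$, the classes $\{F\in\cW_K\mid F[-p_K]\in\cV_i\}$ are torsion classes.
Their sums over $K$ give a chain of torsion pairs $(\cT_i,\cF_i)$ in $\cH^\omega$.

Let $F\in\cW_K$. If $F\in\cT_i$, then $F[-p_K]\in\cH(\cV_i)$. If $F\in\cF_i$, then
$F[1-p_K]\in\cH(\cV_i)$. Indeed, a map from $E\in\cV_i$ to $F[-p_K]$ factors through a minimal
subobject $F'$ of $F$. The fibre $E'$ of $E\to F'[-p_K]$ has $E'[1]\in\cV_0[1]\subset\cV_i$, so
$F'\in\cT_i\cap\cF_i=0$. It therefore suffices to find a model whose points lie in $\cH^\omega$,
each being torsion or torsion-free for every $i$.

We show that this is possible for any $\omega\in\delta^\perp$ and any finite chain of torsion
pairs in $\cH^\omega$, by induction on the number of hyperplanes of the finite arrangement
through $\omega$. Choose a model of $\cH$ on which $\omega$ is nef. If $\omega$ is ample, the
points are simple in $\cH^\omega$ and we are done.

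Otherwise, take a summand $\cW_K$ with $K$ of dimension one. Apply Lemma~\ref{lem:gallery} to
the restricted chain, extended by the zero class. As $\cT_\theta\neq0$, we obtain $\xi$ as in
(b). Extend it by zero on the curves outside $K$, and put $\omega'=\omega-\varepsilon\xi$ for
small $\varepsilon>0$. Then $\omega'$ lies on fewer hyperplanes. A model on which $\omega'$ is
nef shows that $\cH^{\omega'}\subset\cH^\omega$, by Lemma~\ref{lem:models}(ii).

Let $F'$ be the $\cT_i$-part of some $F\in\cH^{\omega'}$. We have $\xi(F)=0$, so either
alternative in (b) gives $\xi(F')\ge0$, that is, $\omega'\cdot F'\le0$. Semistability forces
equality, so $F'$ and $F/F'$ lie in $\cH^{\omega'}$. The torsion pairs thus restrict to
$\cH^{\omega'}$, and the induction goes through.

It remains to see that every bounded preaisle $\cV$ has a model. The preaisles
$\cV^k=\cV\cap\D_Z^{\le k}$ have the model $X$ for $k\ll0$, and equal $\cV$ for $k\gg0$. The
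chains $\cV^k[-1]\supset\cV^{k+1}$ are short, so the first part applies inductively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We build the universal cover of $M$ out of algebraic hearts.

\medskip\noindent
\emph{Step 1: A contractible complex.}
Let $\mathbf V$ be the simplicial complex of short chains. Any non-empty set of bounded
preaisles closed under shifts and finite intersections spans a contractible subcomplex. To see
this, fix a member $\cU$ and consider the simplicial maps $\phi_k(\cV)=\cV\cap\cU[k]$. For a
short chain $(\cV_i)$, every chain
\[ \phi_k\cV_0\supset\dots\supset\phi_k\cV_i\supset\phi_{k+1}\cV_i\supset\dots\supset\phi_{k+1}\cV_r \]
is short, so $\phi_k$ and $\phi_{k+1}$ are homotopic. On a finite subcomplex, $\phi_k$ is the
inclusion for $k\ll0$ and constant for $k\gg0$.

In particular, $\mathbf V$ is contractible. By Lemma~\ref{lem:short}, it is covered by the
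subcomplexes of preaisles with a given model, and their finite intersections are empty or
contractible. Let $\mathbf H$ be the complex whose simplices are the finite sets of algebraic
hearts with a common model. It is covered by full simplices indexed by the models. By
Lemma~\ref{lem:structure}(iii), the two covers have the same nerve. The nerve theorem shows that
$\mathbf H$ is contractible.

As $\mathbf H$ is connected, all algebraic hearts have the same set $\cA$ of hyperplanes. By
Lemma~\ref{lem:roots}(ii), it is the arrangement defining $M$.

\medskip\noindent
\emph{Step 2: Comparing two models.}
Let $X_1,X_2$ be models of a heart $\cH$ with alcove $a$, and let $a'$ be another alcove. We
claim that
\begin{quote}
$\cH_{a'}(X_1)=\cH_{a'}(X_2)$ if and only if $\Amp(X_1)$ and $\Amp(X_2)$ lie on the same side of
every hyperplane of $\cA$ separating $a$ from $a'$.
\end{quote}
For sufficiency, a minimal gallery reduces us to alcoves adjacent along $S^\perp$, with $S$
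simple in $\cH$. On $X_j$, the object $S$ is either a one-dimensional sheaf or the shift of one,
according to the side on which $\Amp(X_j)$ lies. In the first case $\Hom(\cO_x,S)=0$, since a
non-zero map would be onto in $\cH$, hence onto as a map of sheaves. So $X_j$ is a model of the
simple tilt at $S$, whose alcove is $a'$ by the proof of Lemma~\ref{lem:gallery}. In the second
case, exchanging $a$ and $a'$ shows that $\cH$ is the simple tilt of $\cH_{a'}(X_j)$ at $S[-1]$.
Either way, $\cH_{a'}(X_j)$ depends only on $\cH$, $S$ and the side.

For necessity, let $\cH'$ be the common heart over $a'$. By Lemma~\ref{lem:sheaves} on $X_1$,
the intersection of the aisles of $\cH$ and $\cH'$ is the aisle of an algebraic heart $\cH''$,
with alcove $a''$ say. It is a tilt of both $\cH$ and $\cH'$, and has both $X_j$ as models. By
symmetry, it suffices to treat a hyperplane separating $a$ from $a''$.

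A general segment from $\theta\in a$ to $\theta''\in a''$ meets this hyperplane in a point
$\theta_1$. By Lemma~\ref{lem:roots}(i), the hyperplane is $B^\perp$ for a $\theta_1$-stable
$B\in\cH$. Then $\theta''$ is negative on all non-zero subobjects of $B$, so
$B\in\cH\cap\cH''[-1]$. Hence $B$ is a sheaf on both models, and both ample cones are positive
on it.

\medskip\noindent
\emph{Step 3: The universal cover.}
Extend $\beta\mapsto\theta_\beta$ to $P\otimes\C$. For an alcove $a$, put
\[ U_a=\{z\mid\theta_z(v)\notin\R_{\le0}\text{ whenever }v^\perp\in\cA
   \text{ and }v\text{ is positive on }a\}. \]
These sets are open. They cover $M$, since $z\in M$ lies in $U_a$ when its real part lies in
$\bar a$. On $U_{a_0}\cap\dots\cap U_{a_r}$, moving the real part linearly to a point of $a_0$ is
a deformation retraction. It shows that the components of this intersection are contractible,
and that they correspond to the chambers in $\delta^\perp$ of the hyperplanes separating some of
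the $a_i$.

For each algebraic heart $\cH$ with alcove $a$, take a copy $U_\cH$ of $U_a$. Identify
$(\cH,z)$ with $(\cH',z)$ if the two hearts have a common model on which $\im z$ is nef. For
$z\in U_a\cap U_{a'}$, the class $\im z$ lies on no separating hyperplane. So, by
Lemma~\ref{lem:models}(iii) and Step~2, all models of $\cH$ on which $\im z$ is nef have the
same heart over $a'$, and this heart is locally constant in $z$. The identification is therefore
an equivalence relation and defines a covering space $\widetilde M\to M$.

Finitely many sheets $U_\cH$ meet if and only if the hearts have a common model. By Step~2, they
then meet in a single component of the corresponding intersection in $M$. Hence
$\widetilde M\simeq\mathbf H$ is contractible. In particular, it is the universal cover.

A model $X'$ determines a lift to $\widetilde M$ of the convex set $\{\im z\in\Amp(X')\}$, which
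we call its \emph{tube}. Every lift of the set over a chamber is the tube of a unique model.

\medskip\noindent
\emph{Step 4: The group.}
A normalised autoequivalence $\Phi$ acts on $\widetilde M$. By \eqref{eq:RR}, it covers the
affine map of $P$ given by $\det F\mapsto\det\Phi(F)$ for $F$ of rank one. If $\Phi$ preserves
the tube of $X$, it permutes the points, so it is a line bundle twist
\cite[Corollary~5.23]{Hu}. Line bundles act by translations. Thus only the identity fixes a
point of this tube, and the action is faithful.

By Lemma~\ref{lem:weyl} below, $\Phi$ covers an element of $P\rtimes W$. The same lemma shows
that a model whose ample cone meets $w\Amp(X)$, with $w\in W$, is the image of $X$ under an
autoequivalence with linear part $w$. Such models exist by Lemma~\ref{lem:models}(iii), so
$P\rtimes W$ preserves $M$. A lift $b$ of an element with linear part $w$ carries the tube of
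$X$ to the tube of such a model. After composing the corresponding autoequivalence with a line
bundle twist, it covers the same affine map as $b$ and agrees with $b$ on the tube. So it equals
$b$, and the group is $G_y$.

Over the regular locus, $\Phi$ is the twist by the class of $\det\Phi(\cO)$ in $\Cl(R)=P/Q$. This
class vanishes exactly when $\Phi$ covers an element of $Q\rtimes W$.
\end{proof}

Crepant resolutions of $R$ are isomorphic in codimension one, so strict transform identifies
their Picard groups with $P$. For a model $X'$, let $w(X')\in\mathrm{GL}(P)$ be the linear part
of the map induced by its equivalence. Thus $\Amp(X')$ is the image under $w(X')$ of the strict
transform of the ample cone. That strict transform lies in
$\cK=\{D\mid D\cdot\ell_E>0\text{ for all }E\}$.

\begin{lemma}\label{lem:weyl}\leavevmode
\begin{itemize}
\item[(i)] We have $w(X')\in W$, and $w\cK\cap\cK=\emptyset$ for $1\ne w\in W$.
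\item[(ii)] If $\Amp(X')$ meets $w\Amp(X)$ for some $w\in W$, then $w(X')=w$ and $X'\cong X$
over $R$.
\item[(iii)] The strict transform of a tilting bundle $V$ on $X$ to any projective crepant
resolution $X''$ is a tilting bundle.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Spread the equivalence out to an \'etale neighbourhood. Let $u$ be a general closed point of
a codimension two component of the singular locus. There the singularity is the product of a Du
Val point and a smooth germ \cite{Re}, and the two resolutions coincide. So $P_u$ and $Q_u$ are
the weight and root lattices, and we obtain an autoequivalence of $\D(X_u)$.

By Step~1 for $X_u$, its linear part $w_u$ preserves the root system. It acts trivially on
$P_u/Q_u=\Cl(R_u)$, on which diagram automorphisms act faithfully. So $w_u$ lies in the Weyl
group. The restriction $r\colon P\to P_u$ satisfies $r\,w(X')=w_u\,r$. Its image is invariant
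under the monodromy of the Dynkin diagram and contains a regular vector. Therefore $w_u$
commutes with the monodromy.

The centraliser of the monodromy is generated by the longest elements of the orbits of nodes
\cite{St}. These orbits are the divisors $E$ over the given component, and the longest elements
act on invariant classes as the $s_E$. So some $w\in W$ satisfies $r\,w=r\,w(X')$ for every
component. Both $w$ and $w(X')$ are the identity modulo $Q$, and the maps $r$ are jointly
injective on $Q$. Hence $w=w(X')$. The same injectivity gives the second assertion, as each $r$
maps $\cK$ into the open dominant chamber.

(ii) By (i), $w(X')=w$. The two resolutions then share an ample class, so they are isomorphic.

(iii) Take a general ample class on $X''$, and the model $X'$ of the heart of $V$ whose cone
$\Amp(X')$ contains it. As in (ii), $w(X')=1$ and $X'\cong X''$. Thus $V$ corresponds to a
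tilting bundle $V''$ on $X''$. At each $u$ we get two models of one heart with the same ample
cone, and these coincide by Lemma~\ref{lem:models}(iii). So the equivalence preserves
skyscraper sheaves outside codimension two. Hence $V''$ is the strict transform of $V$, up to a
line bundle.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\noindent
We return to a projective $X$ satisfying (1) and (2). By \cite[Theorem~A]{V1}, there is a bundle
$V$ on $X$ which is tilting locally over $Y$. With $\Lambda=f_*\mathcal End(V)$, it gives an
equivalence $\D(X)\cong D^b(\Coh\Lambda)$. The proof has four steps:
\begin{itemize}
\item[1.] Construct $\rho\colon\Aut(\D(X))\to(\Cl(Y)\rtimes\Aut(Y))\times\Z[1]$.
\item[2.] Show that $\rho$ is onto.
\item[3.] Identify $\ker\rho$ with the sections of a sheaf whose stalks are the $B_y$.
\item[4.] Compute how the germs of a section vary.
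\end{itemize}

\medskip\noindent
\emph{Step 1.}
Suppose $E\otimes\omega_X\cong E$, and pull $E$ back to the normalisation of a curve $C$ in its
support. Some cohomology sheaf has positive rank, and comparing degrees gives $K_X\cdot C=0$. So
an indecomposable such $E$ is supported on one fibre of $f$.

An autoequivalence $\Phi$ commutes with $-\otimes\omega_X$. The category $\D_y$ of complexes
supported over $y$ is generated by the $\cO_x$ and the $\cO_C(k)$. These are indecomposable,
invariant under $\omega_X$, and connected by non-zero maps. Hence $\Phi(\D_y)=\D_{g(y)}$ for a
bijection $g$ of closed points. The image in $Y$ of the support of an object is detected by maps
to the $\D_y$. So $g$ is a homeomorphism, and passing to quotient categories gives compatible
equivalences $\D(f^{-1}U)\cong\D(f^{-1}gU)$ for open $U\subset Y$.

It follows that $T=\Phi(V)$ is tilting locally over $Y$, and that
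$g_*\Lambda\cong f_*\mathcal End(T)$ as sheaves of $\C$-algebras. Both endomorphism algebras are
reflexive and are Azumaya over $Y^\circ$, so both have centre $\cO_Y$. Thus $g\in\Aut(Y)$. Over
$Y^\circ$, the functor $\Phi$ sends $\cO_x$ to a shift of $\cO_{g(x)}$. So it has the form
$g_*(L\otimes-)[k]$ there, with $L\in\Pic(Y^\circ)=\Cl(Y)$ \cite[Corollary~5.23]{Hu}. This
defines $\rho$.

\medskip\noindent
\emph{Step 2.}
The map $\Pic(X)\to\Cl(Y)$ is onto. For $g\in\Aut(Y)$, regard $g\circ f$ as a second crepant
resolution $X''\to Y$, whose source is $X$. By Lemma~\ref{lem:weyl}(iii), the strict transform
of $V$ is a bundle on $X''$ which is tilting locally over $Y$. Its endomorphism algebra is again
$\Lambda$. The resulting equivalence $\D(X'')\cong\D(X)$ is an autoequivalence lying over $g$.

If (3) holds, the subgroup $(P'\rtimes\Aut(X))\times\Z[1]$ of $A(X)$ maps isomorphically onto
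the target of $\rho$. This gives the semi-direct product.

\medskip\noindent
\emph{Step 3.}
For \'etale $U\to Y$, consider pairs $(T,\iota)$, where $T\in\D(X_U)$ is tilting locally over
$U$ and $\iota\colon\Lambda_U\cong f_*\mathcal End(T)$ is an isomorphism of $\cO_U$-algebras. By
derived Morita theory, such pairs amount to $U$-linear autoequivalences. They glue in the
\'etale topology, because the negative relative Ext sheaves of $T$ vanish \cite[\S3.2]{BBD}. The
automorphisms of a pair are the units on $U$.

Let $\cB(U)$ be the group of isomorphism classes of pairs that become isomorphic to
$(V,\mathrm{id})$ over $U^\circ$. Since $\cO(U)^\times=\cO(U^\circ)^\times$, such a
trivialisation is unique up to a unique automorphism of the pair. Hence $\cB$ is a sheaf. Pairs
and isomorphisms over $R_y$ extend to \'etale neighbourhoods, so the stalk of $\cB$ at $y$ is
$B_y$ by Theorem~\ref{thm:local}.

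An element $\Phi\in\ker\rho$ gives a pair by Step~1, and so a $Y$-linear autoequivalence $\Psi$.
Then $\Psi^{-1}\Phi$ fixes $V$ together with the action of $\Lambda$. It therefore fixes every
$\cO_x$, so it is a line bundle twist, and $\Phi$ is $Y$-linear. A $Y$-linear autoequivalence
is determined by its pair. Thus $\ker\rho=\cB(Y)$.

\medskip\noindent
\emph{Step 4.}
Let $\Phi$ be a normalised autoequivalence over a neighbourhood of $y$, with germ $b\in G_y$. We
show that its germ at nearby points $y'$ is $r_*b$.

Up to $P_y$ there are finitely many alcoves, so the corresponding tilting bundles on $X_y$ all
extend as tilting bundles over one neighbourhood. By \eqref{eq:RR}, the alcove of
$T=\bigoplus T_i$ consists of the points
\[ \sum c_i\det T_i\Big/\sum c_i\rk T_i\qquad\text{with all }c_i>0. \]
So $r$ maps the alcove $a$ of $T$ into the alcove $a'$ of its restriction. The preimage of a
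hyperplane of $M_{y'}$ is a hyperplane, because $r$ preserves ampleness. It meets no alcove, so
it is a hyperplane of $M_y$. Hence $r(M_y)\subset M_{y'}$ and $r(U_a)\subset U_{a'}$.

Choose a path in $\widetilde M_y$ from a point $z_0$ of the tube of $X_y$ to $b(z_0)$. We may
assume that it runs through finitely many sheets and changes sheet only inside tubes. Shrink the
neighbourhood so that the finitely many tilting objects and models involved extend to it. Their
restrictions to $y'$ describe the lift to $\widetilde M_{y'}$ of the image path. That lift ends
at $\Phi_{y'}(\tilde rz_0)$. So $\tilde r\circ b$ and $\Phi_{y'}\circ\tilde r$ cover the same
map and agree at $z_0$, and hence are equal. This equation determines $\Phi_{y'}$, since only
the identity fixes a point of the tube of $X_{y'}$.

The families of germs of sections of $\cB$ are therefore exactly the elements of $B(X)$. This
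proves Theorem~\ref{thm:main}. \qed

\section{Surfaces, threefolds, toric varieties and proof of Theorem \ref{thm:classes}}

\noindent
\emph{Surfaces.}
We use Zariski decomposition as in \cite{BP}. A curve with $K_X\cdot C=0$ is orthogonal to the
positive part of the big divisor $\pm K_X$. By the Hodge index theorem these curves span a
negative definite lattice, and by adjunction they are $-2$-curves. So they form finitely many
$ADE$ configurations, and Artin's contraction satisfies (1) and (2).

Here $Q_y\rtimes W_y$ is the affine Weyl group, so $B_y$ is the affine braid group \cite{Ng}. The
simple objects of an algebraic heart are spherical, and the simple tilt at $S$ is the image of
the heart under the inverse twist in $S$. Any two algebraic hearts are linked by simple tilts,
by Lemma~\ref{lem:sheaves} and the connectedness of $\mathbf H$. So the twists in the simple
objects of the standard heart generate a subgroup of $B_y$ that is transitive on algebraic
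hearts. The affine Weyl group acts freely on alcoves, so $B_y$ acts freely on algebraic hearts.
These twists therefore generate $B_y$. Conversely, by Step~1 of Section~\ref{sec:proof}, any
spherical object is supported on an exceptional fibre, so its twist lies in $B(X)$.

\medskip\noindent
\emph{Threefolds.}
The base point free theorem gives the contraction in (1), and its fibres have dimension at most
one by assumption. A canonical Gorenstein threefold singularity that is not cDV is the centre of
a crepant divisor \cite[\S5.3]{KM}. Every crepant divisor appears on $X$, so this cannot occur.

\medskip\noindent
\emph{Toric varieties.}
The nef and big divisor $-K_X$ defines a toric morphism as in (1). A maximal cone of $Y$ is the
cone over a lattice polytope $\Delta$ of dimension $n-1$, and $X$ gives a unimodular
triangulation of $\Delta$. An interior lattice point of $k\Delta$ lies in a cone of $X$ with at
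most $k$ rays, whose orbit is contracted to a point. As this orbit has dimension at most one, we
get $k\ge\dim\Delta$.

Batyrev and Nill \cite{BN} show that a polytope with this property is a Lawrence prism or an
exceptional simplex. The corresponding affine charts are
\[ uv=x_1^{h_1}\cdots x_{n-1}^{h_{n-1}}\qquad\text{and}\qquad
   \{w^2=x_1x_2x_3\}\times\C^{n-3}. \]
All their singular points are cDV. The torus has connected stabilisers, so its action identifies
the $M_y$ and $B_y$ along each orbit canonically, and $r$ is the identity along an orbit. An
element of $B(X)$ thus consists of one element for each orbit, compatible with the maps $r_*$
between incident orbits. \qed

\section{Fourfolds and proof of Theorem \ref{thm:fourfold}}

\noindent
The construction is modelled on the universal flop of length two \cite{CM}. Let $a,b$ be
coordinates on $\PP^1$. Then $X$ is given by
\[ c^2=q_0a^2+2q_1ab+q_2b^2,\qquad ga+hb+tc=0, \]
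where $q_i,g,h,t$ are general forms on $\PP^4$ of degrees $2,e,e,e-1$. It is smooth by Bertini's
theorem, and $\omega_X=\cO(e-4,0)$. The fibres of $X\to\PP^4$ are intersections of a conic with
a line. Let $f\colon X\to Y$ be the Stein factorisation. It satisfies (1), and $Y$ is the double
cover of $\PP^4$ defined by the discriminant.

\begin{lemma}\label{lem:example}
The morphism $f$ is small and satisfies (2). The singular locus of $Y$ consists of two smooth,
connected, locally closed curves $\Gamma,\Gamma'$ of ordinary double points and a non-empty
finite set $\Sigma$. For $p\in\Sigma$ we have
\[ M_p=\{(z_1,z_2)\in\C^2\mid z_1,\ z_2,\ z_1+z_2\notin\Z\}. \]
Near $p$, the curve $\Gamma$ has two branches, on which $r$ is $z_1$ and $z_2$ respectively. The
curve $\Gamma'$ has one branch, on which $r$ is $z_1+z_2$.
\end{lemma}

\begin{proof}
Where $t\ne0$, eliminating $c$ gives
\[ (t^2q_0-g^2)a^2+2(t^2q_1-gh)ab+(t^2q_2-h^2)b^2=0. \]
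The three coefficients are general members of linear systems that embed $\{t\neq0\}$. So they
vanish transversally along an irreducible curve $\Gamma$. This is a curve of ordinary double
points of $Y$, with fibres $\PP^1$.

Where $t=0$, the fibre is finite unless $g=h=0$. Over the smooth connected curve $g=h=t=0$, it
is the whole conic. Let $\Sigma$ be the set of zeros of $q_1^2-q_0q_2$ on this curve, all of
which are simple, and let $\Gamma'$ be its complement. Along $\Gamma'$ the conic is smooth, and
the discriminant is a non-degenerate quadratic form in $g,h,t$.

Near $p\in\Sigma$, a linear change of $a,b,c$ brings the equations to the form
\[ ac=\varepsilon b^2,\qquad\xi a+\eta b+\zeta c=0, \]
where $\varepsilon,\xi,\eta,\zeta$ are \'etale local coordinates on $\PP^4$. The discriminant is
$\eta^2-4\varepsilon\xi\zeta$. So $Y$ is locally $uv=\varepsilon\xi\zeta$, with a Du Val section
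of type $A_2$, and the fibre consists of the two lines $ac=0$. The branches $\varepsilon=\xi=0$
and $\varepsilon=\zeta=0$ of the singular locus carry one line each, so they belong to $\Gamma$.
The branch $\xi=\zeta=0$ carries the whole conic.
\end{proof}

\begin{lemma}
The group $\Aut(Y)$ is finite, and $A(X)$ is finitely generated.
\end{lemma}

\begin{proof}
For $e\ge5$, the variety $Y$ is of general type. For $e=2$ it is Fano, so $\Aut(Y)$ is a linear
algebraic group. Its identity component acts on $\PP^4$ with finite kernel. It preserves the
elliptic quartic $\overline{\Gamma'}$, so it fixes this curve and its span $\{t=0\}$ pointwise.
A non-trivial one-parameter subgroup would thus act on $\{t\neq0\}$ by translations or
homotheties, and its invariant curves would be lines. But $\overline\Gamma$ is singular.

Finally, $\Aut(X)\subset\Aut(Y)$, and $\Pic(X)$ is finitely generated because
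$H^1(\cO_X)=H^1(\cO_Y)=0$.
\end{proof}

Fix $p\in\Sigma$, and put $s_j=\exp(2\pi iz_j)$. Then $G_p=\pi_1(N\setminus D)$, where
\[ N=(\C\setminus\{0,1\})^2,\qquad D=\{s_1s_2=1\}\subset N. \]
We have $\pi_1(N)=F\times F$ with $F$ free of rank two. Let $H\subset G_p$ be the preimage of
the diagonal subgroup.

Let $A'\subset\Aut(\D(X))$ be generated by $B(X)$ and $\Pic(X)$. We claim that taking germs at
$p$ maps $A'$ onto $H$. An element of $B(X)$ is constant along the connected curve $\Gamma$, so
its germ lies in $H\cap\pi_1(M_p)$ by Lemma~\ref{lem:example}. Conversely, given
$b\in H\cap\pi_1(M_p)$, place $b$ at every point of $\Sigma$, its common image under $z_1$ and
$z_2$ along $\Gamma$, and its image under $z_1+z_2$ along $\Gamma'$. This is an element of
$B(X)$. Line bundles on $X$ have equal degrees on the two lines over $p$, again because $\Gamma$
is connected, so their germs lie in $H$. The bundle $\cO(0,1)$ has degrees $(1,1)$, and so
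generates $H/(H\cap\pi_1(M_p))\cong\Z$. This proves the claim.

By Theorem~\ref{thm:main}, the subgroup $A'\times\Z[1]$ has finite index in $\Aut(\D(X))$. So
Theorem~\ref{thm:fourfold} follows from the next lemma.

\begin{lemma}
The abelianisation of $H$ has infinite rank.
\end{lemma}

\begin{proof}
Let $N'\to N$ be the covering given by the diagonal subgroup, and let $D'$ be the preimage of
$D$. Then $H=\pi_1(N'\setminus D')$. The space $N'$ is aspherical with free fundamental group,
so $H_2(N')=0$. The Gysin sequence therefore embeds $H_0(D')$ into $H_1(N'\setminus D')$.

The components of $D'$ correspond to the double cosets of the diagonal and the image of
$\pi_1(D)$ in $F\times F$. Consider the invertible function
\[ \frac{(s_1-1)^2}{s_1}\Big/\frac{(s_2-1)^2}{s_2} \]
on $N$. It equals $1$ both on $\{s_1=s_2\}$ and on $D$. Its winding number is thus a surjection
$F\times F\to\Z$ which is constant on double cosets. Hence $D'$ has infinitely many components.
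\end{proof}

\end{document}
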